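# Maximal Local Time of a Random Walk on an Arbitrary Subset

Claude

*Autonomous unpublished manuscript*

*Abstract*: For every subset $A$ of a square of side $N$ and every level $m=O((\log N)^2)$, we determine up to constant factors the probability that a planar random walk, run on the scale of the square, visits some site of $A$ at least $m$ times. It is comparable to the corresponding probability on the dyadic tree of $A$, which is given by an explicit recursion. The result holds for all Markov chains with a logarithmic Green function, reversible or not. In dimension $d\ge3$ the answer is an explicit capacity.

AMS Subject Classification: Primary 60G50; Secondary 60J55, 60J45, 60G70.

Keywords: maximal local time, thick points, intersection-equivalence, capacity.

## 1. Introduction and main results

Let $S_0,S_1,\dots$ be a random walk on $\mathbb Z^d$. Its local time and its maximal local time on a set $A$ are
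$$\xi(x,s)=\#\{0\le k\le s:\ S_k=x\},\qquad \xi_A(s)=\max_{x\in A}\xi(x,s).$$
For a transient or killed Markov chain we write $\xi(x)$ and $\xi_A$ for the values at $s=\infty$, and $G(x,y)=\mathbf E_x\xi(y)$.

Csáki, Földes and Révész [2] studied $\xi_A$ for balls and subspaces. They asked for the exact constants, for the role of the shape of $A$, and for the role of the step distribution. We determine the tail of $\xi_A$ up to constant factors, with no assumption on the shape of $A$.

For a finite set $A$ and an integer $m\ge1$ put
$$w_y=\mathbf P_y\big(\xi(y)=m,\ \xi(z)<m\text{ for all }z\in A\setminus\{y\}\big),\qquad \mathrm{Cap}_m(A)=\sum_{y\in A}w_y .$$
We shall see that, for every initial distribution,
$$\mathbf P(\xi_A\ge m)=\sum_{y\in A}\mathbf E\xi(y)\,w_y .\tag{1.1}$$
So $\mathrm{Cap}_1$ is the usual capacity, and $\mathrm{Cap}_m$ plays the same part for sites visited $m$ times.

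### 1.1 Dimension two

We begin with the known results that concern us. Let $L$ be the set of lattice points on a line $a_1x_1+a_2x_2=0$ with integer coefficients. Let $B(r)$ be the disc of radius $r$ about the origin.

**Theorem A** (Dembo, Peres, Rosen and Zeitouni [4]). *For the simple walk, $\xi_{\mathbb Z^2}(s)/(\log s)^2\to1/\pi$ a.s.*

**Theorem B** ([2]). *For the simple walk started at the origin, the following hold almost surely.*

- *The limit points of $\xi_L(s)/(\log s)^2$ lie in $[1/(8\pi),1/(2\pi)]$.*
- *For $0<\alpha\le1/2$, those of $\xi_{B(s^\alpha)}(s)/(\log s)^2$ lie in $[4\alpha^2/\pi,2\alpha/\pi]$.*
- *For $r=\exp((\log s)^\beta)$, $1/2\le\beta<1$ and $\varepsilon>0$, eventually $(4/\pi-\varepsilon)(\log s)^{2\beta}\le\xi_{B(r)}(s)\le(\log s)^{2\beta+\varepsilon}$.*

Jego [6] extended Theorem A to symmetric walks of finite variance, and in [7] he conjectured the second order term and a limit law. Rosen [13] proved tightness for the thickest point of Brownian motion in a disc, and posed the same problem for the walk. For arbitrary sets, the closest result is that of Peres [12]. It corresponds to $m=1$ and says that hitting probabilities are comparable to percolation probabilities on a tree. We prove an equivalence of this kind at all levels up to the order of the maximum.

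Let $N=2^{n-1}$ and $V=[0,N)^2\cap\mathbb Z^2$. A *cell of level* $k\in\{1,\dots,n\}$ is a dyadic subsquare of $V$ of side $2^{n-k}$. The cells meeting a nonempty $A\subset V$ form a tree with root $V$ and leaf set $A$.

Run a continuous time walk on this tree, starting at the root. It jumps along each edge at rate one and is killed at rate one while at the root. Let $p(A,t)$ be the probability that it spends time at least $t>0$ at some leaf.

This number is explicit. Let $P_r(h,\cdot)$ be the law of a sum of Poisson$(h/r)$ many independent exponential variables of mean $r$. Given the time $h$ spent at a vertex, the times spent at its children are independent with law $P_1(h,\cdot)$. Hence
$$p(A,t)=\int_0^\infty e^{-h}f_V(h)\,dh,\qquad f_Q=1-\prod_{Q'\text{ child of }Q}(1-P_1f_{Q'}),\qquad f_{\rm leaf}=\mathbf 1_{[t,\infty)}.\tag{1.2}$$

**Theorem 1.1.** *Start the simple walk at a uniform point of $V$ and kill it on leaving $B(4N)$. Let $g=(2/\pi)\log2$. For every $K$ there are $c,C,n_0>0$ such that, for all $n\ge n_0$, all $A\subset V$ and all $1\le m\le Kn^2$,*
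$$c\,p(A,m/g)\le\mathbf P(\xi_A\ge m)\le C\,p(A,m/g).\tag{1.3}$$

Only the Green function on $A$ matters, and only up to a bounded error.

**Theorem 1.2.** *Let $g,K>0$. Consider any Markov chain, possibly killed, whose countable state space contains $A\subset V$. Suppose that for all $x,y\in A$,*
$$\big|G(x,y)-g\big(n-\log_2(1+|x-y|)\big)\big|\le K,\qquad 1/K\le\mathbf E\xi(x)\le K.\tag{1.4}$$
*Then (1.3) holds for $n\ge n_0$ and $1\le m\le Kn^2$, with $c,C,n_0$ depending only on $g$ and $K$.*

Equivalently, $\mathrm{Cap}_m(A)\asymp p(A,m/g)$. By (1.1), every other initial distribution then satisfies
$$c\min_{x\in A}\mathbf E\xi(x)\le\frac{\mathbf P(\xi_A\ge m)}{p(A,m/g)}\le C\max_{x\in A}\mathbf E\xi(x).\tag{1.5}$$

Our first corollary says that the shape matters only through its bi-Lipschitz class.

**Corollary 1.1.** *In Theorem 1.1, suppose that $A,A'\subset V$ are related by a bijection that distorts distances by a factor at most $K$. Then $\mathbf P(\xi_A\ge m)\asymp\mathbf P(\xi_{A'}\ge m)$, with constants depending only on $K$.*

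Results on trees now transfer to the plane. We use the following one.

**Theorem C** (Biskup and Louidor [1]). *On the $b$-ary tree of depth $n$, $b\ge2$, let $\ell^*$ be the maximal time spent at a leaf, given that the time spent at the root is $h>0$. Then for every real $u$,*
$$\mathbf P\Big(\sqrt{\ell^*}\le n\sqrt{\log b}-\frac{\log n}{\sqrt{\log b}}+u\Big)\to\mathbf E\exp\big(-Z_he^{-2u\sqrt{\log b}}\big),$$
*where $0\le Z_h<\infty$ and $\mathbf P(Z_h>0)>0$.*

**Corollary 1.2.** *Consider an irreducible walk on $\mathbb Z^2$, started at the origin, with mean zero, a finite moment of some order greater than two, and covariance matrix $\Gamma$. Put $\pi_\Gamma=2\pi\sqrt{\det\Gamma}$. Let $A=\mathbb Z^2$ and $\delta=2$, or $A=L$ and $\delta=1$. Then*
$$\xi_A(s)=\frac{\delta}{2\pi_\Gamma}(\log s)^2-\frac2{\pi_\Gamma}\log s\,\log\log s+O_{\mathbf P}(\log s).$$

Here $O_{\mathbf P}(\log s)$ means that the remainder divided by $\log s$ is tight. We also obtain exact constants in Theorem B.

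**Corollary 1.3.** *Let $r=s^\alpha$ with $0<\alpha\le1/2$, or $r=\exp((\log s)^\beta)$ with $1/2<\beta<1$. For the simple walk started at the origin, almost surely,*
$$\lim_{s\to\infty}\frac{\xi_L(s)}{(\log s)^2}=\frac1{2\pi},\qquad\lim_{s\to\infty}\frac{\xi_{B(r)}(s)}{(\log r)^2}=\frac4\pi.$$

### 1.2 Dimension three and higher

Here no tree is needed. Let $\rho<1$ be the return probability of the simple walk.

**Theorem 1.3.** *For the simple walk on $\mathbb Z^d$, $d\ge3$, every finite nonempty $A$ and every $m\ge1$,*
$$\frac1{\mathrm{Cap}_m(A)}\asymp\min_\mu\Big\{\sum_{x,y}G(x,y)\mu(x)\mu(y)+\rho^{-m}\sum_x\mu(x)^2\Big\}.$$
*The minimum is over probability measures on $A$, and the constants depend only on $d$.*

Section 2 develops three tools. The first is a comparison inequality for local times, which reduces the chain to a tree on one side and to Brownian motion on the other. It is in the spirit of Slepian's lemma; see [5] for inequalities of Gaussian type for permanental processes.

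The second is a system of second moment weights built from (1.2). It draws on the capacity methods of Lyons [10] and of Pemantle and Peres [11]. Lemma 2.4 is a Hilbert space version of the passage from trees to Euclidean space in [11].

The third is a two-point estimate for Brownian local times on circles. The decomposition into excursions follows [4, 7, 13], but we treat the dependence on their endpoints by exchangeability.

Sections 3 and 4 prove the theorems, and Section 5 gives an application and some open problems. The letters $c,C$ stand for positive constants that may change at each occurrence.

## 2. Preliminary facts and lemmas

**Fact 1.** The first condition in (1.4) holds on $V$ for the walk of Theorem 1.1. It also holds, with $g=(2/\pi_\Gamma)\log2$, for a walk as in Corollary 1.2 killed with probability $N^{-2}$ at each step.

The first statement follows from the asymptotics of the potential kernel [9, Chapter 4]. For the second, let $\chi$ be the characteristic function of a step. Then
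$$G(0,x)=\frac1{(2\pi)^2}\int_{[-\pi,\pi]^2}\frac{e^{-\mathrm i\theta\cdot x}\,d\theta}{1-(1-N^{-2})\chi(\theta)}.$$
We have $1-\chi(\theta)=\frac12\theta\cdot\Gamma\theta+O(|\theta|^{2+\varepsilon})$ and $\mathrm{Re}(1-\chi(\theta))\ge c|\theta|^2$. So replacing the denominator by $N^{-2}+\frac12\theta\cdot\Gamma\theta$ causes a bounded error. The result is $(2/\pi_\Gamma)\log(N/(1+|x|))+O(1)$ for $|x|=O(N)$.

Averaging the first condition gives the second on $V$, for a uniform starting point in $V$. The same applies to a segment of $N$ consecutive points of $L$. In particular, Theorem 1.1 follows from Theorem 1.2.

### 2.1 A comparison inequality

**Lemma 2.1.** *Let $A$ be a finite set of transient states of a Markov chain. On another filtered probability space, let $U^x,R^x$ $(x\in A)$ be adapted processes such that:*

- *$U^x$ is bounded, càdlàg and eventually zero, and $U^x_0$ is deterministic;*
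- *$R^x$ is continuous and increasing, with $R^x_0=0$;*
- *$U^x+R^x$ is a martingale, and $U^x=G(x,x)-1$ holds $dR^x$-a.e.*

*Given these processes, let $\Pi_x$ be independent Poisson variables with means $R^x_\infty$. If $U^y\ge G(x,y)$ holds $dR^x$-a.e. for all $x\ne y$, then*
$$\mathbf P(\max_x\Pi_x\ge m)\le\sum_yU_0^y\,w_y.$$
*If instead $U^y\le G(x,y)$ holds $dR^x$-a.e. for all $x\neq y$, the reverse inequality holds.*

**Proof.** For $k\in\mathbb Z_+^A$ let $F(k)=\mathbf 1\{\max_xk_x\ge m\}$ and $\nabla_xF(k)=F(k+e_x)-F(k)$. Put
$$w_y(k)=\mathbf E_y\nabla_yF(k+\xi-e_y)=\mathbf P_y\big(k_y+\xi(y)=m,\ k_z+\xi(z)<m\text{ for }z\ne y\big).$$
Then $w_y(0)=w_y$, and $\nabla_xw_y\le0$ for $x\ne y$.

Let $\xi^{(s)}$ count the visits from time $s$ on. Sum $F(k+\xi^{(s)})-F(k+\xi^{(s+1)})$ over $s$ and use the Markov property. For any initial law this gives
$$\mathbf EF(k+\xi)=F(k)+\sum_y\mathbf E\xi(y)\,w_y(k).$$
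The case $k=0$ is (1.1). Now start the chain at $x$ and apply this identity twice: at time $0$ with $k$, and at time $1$ with $k+e_x$. With $G^+=G-I$, subtraction gives
$$\nabla_xF-w_x=-\sum_yG^+(x,y)\nabla_xw_y.\tag{2.1}$$

Let $\Pi_x(s)$ be independent rate one Poisson processes evaluated at $R^x_s$, and enlarge the filtration by them. Their compensators are the $R^x$. They have no common jumps with each other or with $U$. Consider the bounded process
$$Y_s=F(\Pi(s))+\sum_yU^y_s\,w_y(\Pi(s)).$$
By the product rule and (2.1), its drift is
$$\sum_x\Big(\nabla_xF-w_x+\sum_yU^y\nabla_xw_y\Big)dR^x=\sum_{x\neq y}\big(U^y-G(x,y)\big)\nabla_xw_y\,dR^x.$$
So $Y$ is a supermartingale in the first case and a submartingale in the second. Compare $Y_0$ with $\mathbf EY_\infty$. $\Box$

### 2.2 Local times on a tree

**Fact 2.** The kernels $P_r$ form the semigroup of a zero-dimensional squared Bessel process. They have the following standard properties.

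(a) $P_r(h,[t,\infty))\le\exp\big(-(\sqrt t-\sqrt h)_+^2/r\big)$, by the exponential Markov inequality.

(b) In the square root variables $X,Y>0$, the transition density is
$$p_r(X,Y)=\sqrt{\frac{2X}{rY}}\;e^{-(X-Y)^2/r}J(2XY/r),\qquad J(z)=\sqrt z\,e^{-z}I_1(z).$$
Since $J(z)=c\int_0^{2z}e^{-s}\sqrt{s(1-s/2z)}\,ds$, the function $J$ increases and $z^{-3/2}J(z)$ decreases.

(c) This density is totally positive of order two, being a composition of Poisson and gamma kernels. Consider the law of a positive path at integer times, reweighted by a product of nonnegative functions of single coordinates. By [8], it is stochastically increasing in the starting point, and also in the endpoint if that is prescribed.

**Lemma 2.2.** (i) *Let $q_j(h)=P_j(h,[t,\infty))$. For $j\ge1$ and $X\ge1$,*
$$\partial_X\log q_j(X^2)\le6+2(\sqrt t-X)_+/j.$$

(ii) *Let $Y$ be the value at time $r$ of the square root process bridged from $a$ to $b$ in time $r+r'$. Put $\mu=(r'a+rb)/(r+r')$ and $v=rr'/(r+r')$. Then $\mathbf P(|Y-\mu|>z)\le Ce^{-z^2/(2v)}$, uniformly in $a,b>0$.*

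**Proof.** (i) Fact 2(b) gives
$$\partial_X\log p_j\le\frac2X+\frac{2(Y-X)}j,\qquad\partial_Y\log p_j\le\frac1Y-\frac{2(Y-X)}j.$$
The second bound is at most $-1/\sqrt j$ when $Y\ge X+\sqrt j$. Hence $\mathbf E(Y-X\mid Y\ge\sqrt t)\le(\sqrt t-X)_++2\sqrt j$. Now average the first bound over $Y\ge\sqrt t$.

(ii) The density of $Y$ is proportional to $e^{-(Y-\mu)^2/v}\omega(Y)$, where $\omega$ increases and $\omega(Y)/Y^3$ decreases. Thus
$$\omega(Y)\le\omega(\mu+\sqrt v)\max(1,|Y-\mu|/\sqrt v)^3.$$
The normalizing integral is at least $c\sqrt v\,\omega(\mu+\sqrt v)$, and the claim follows. $\Box$

In the rest of this subsection the tree may be any rooted tree with levels $1,\dots,n$, at most four children per vertex, and all leaves at level $n$. Let $A$ be its leaf set. We write $Q_k(x)$ for the ancestor of $x$ at level $k$, and $x\wedge y$ for the level of the last common ancestor.

The times spent along a branch form a Markov chain $\ell=(\ell_1,\dots,\ell_n)$ with kernel $P_1$, where $\ell_1$ is standard exponential. When some leaf first accumulates time $t$, the further time spent there is exponential with mean $n$. Therefore
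$$p(A,t+s)\ge e^{-s/n}p(A,t).\tag{2.2}$$

For a vertex $Q$ of level less than $n$, with children $Q'$, put $p_{Q'}=P_1f_{Q'}$ and
$$\varphi_Q=f_Q\Big/\sum_{Q'}p_{Q'},\qquad\varphi_Q(0)=1.$$
For a leaf $x$ define
$$\psi_{x,k}(\ell)=\mathbf 1\{\ell_n\ge t\}\prod_{j=k}^{n-1}\varphi_{Q_j(x)}(\ell_j),\qquad W_x=\psi_{x,1}.$$
Induction in (1.2) gives, for $Q$ of level $k$,
$$\sum_{x\in Q}\mathbf E(\psi_{x,k}\mid\ell_k=h)=f_Q(h),\qquad\sum_{x}\mathbf EW_x=p(A,t).\tag{2.3}$$
Sums over $x\in Q$ always run over the leaves below $Q$.

**Lemma 2.3.** *Let $Q$ have level $n-j<n$. The function $\varphi_Q$ is decreasing, takes values in $[1/4,1]$, and equals $1$ if $Q$ has only one child. Moreover,*
$$|\log\varphi_Q(h)-\log\varphi_Q(h')|\le16|\sqrt h-\sqrt{h'}|,\qquad1-\varphi_Q(h)\le4^je^{-(\sqrt t-\sqrt h)_+^2/j}.\tag{2.4}$$
*The function $f_Q$ is increasing, and for $1\le h\le h'$,*
$$f_Q(h')\le f_Q(h)\exp\big\{\big(6+2(\sqrt t-\sqrt h)_+/j\big)(\sqrt{h'}-\sqrt h)\big\}.\tag{2.5}$$

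**Proof.** Regard $\varphi=(1-\prod(1-p_i))/\sum p_i$ as a function of the $p_i$. Put $s=\sum_{i\ne1}p_i$ and $q=\prod_{i\ne1}(1-p_i)$, so that $1-s\le q\le e^{-s}$. Then
$$\partial_1\varphi=\frac{q(1+s)-1}{(p_1+s)^2}\in[-1,0].$$
Each $p_i(h)$ is increasing in $h$. It is also $1$-Lipschitz in $\sqrt h$, because the total variation distance between Poisson$(h)$ and Poisson$(h')$ is at most $|\sqrt h-\sqrt{h'}|$. Further, $\varphi\ge\max p_i/\sum p_i\ge1/4$ and $1-\varphi\le\sum p_i\le4^jq_j(h)$. This proves the statements on $\varphi_Q$.

By (2.3), $f_Q(h)/q_j(h)$ is the expectation of a decreasing function of the path, given $\ell_{n-j}=h$ and $\ell_n\ge t$. By Fact 2(c) it decreases in $h$. So (2.5) follows from Lemma 2.2(i). $\Box$

We now evaluate all the weights $W_x$ on a single copy of $\ell$. Let $\mathbf E_k$ denote conditional expectation given $\ell_1,\dots,\ell_k$. For a symmetric function $\kappa:A^2\to\{1,\dots,n\}$ put
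$$\mathcal I(\kappa)=\sum_{x,y\in A}\mathbf E\big[\mathbf E_{\kappa(x,y)}W_x\cdot\mathbf E_{\kappa(x,y)}W_y\big].$$

**Lemma 2.4.** *Suppose that for each $k$ the relation $\kappa(x,y)\ge k$ depends only on $Q_k(x)$ and $Q_k(y)$, and relates each vertex of level $k$ to at most $b$ vertices. Then $\mathcal I(\kappa)\le4b\,p(A,t)$.*

**Proof.** Let $\mathbf D_1=\mathbf E_1$, $\mathbf D_k=\mathbf E_k-\mathbf E_{k-1}$ and $W_Q=\sum_{x\in Q}W_x$. Martingale differences are orthogonal. So, with $Q,Q'$ ranging over level $k$,
$$\mathcal I(\kappa)=\sum_k\sum_{Q,Q'\text{ related}}\mathbf E[\mathbf D_kW_Q\,\mathbf D_kW_{Q'}]\le b\sum_k\sum_Q\mathbf E(\mathbf D_kW_Q)^2=b\,\mathcal I(\wedge).$$

It remains to show $\mathcal I(\wedge)\le4p(A,t)$. A sum $S$ of at most four independent Bernoulli variables satisfies $S(S-1)\le4(S-1)_+$. Taking expectations, the children of $Q$ satisfy
$$\sum_{Q'\ne Q''}p_{Q'}p_{Q''}\le4(1-\varphi_Q)\sum_{Q'}p_{Q'}.$$
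Let $\Phi_Q$ be the product of the factors $\varphi$ over the strict ancestors of $Q$. The pairs $x\neq y$ with last common ancestor $Q$ contribute
$$\mathbf E\Big[\Phi_Q^2\varphi_Q^2\sum_{Q'\ne Q''}p_{Q'}p_{Q''}\Big]\le4\sum_{x\in Q}\mathbf E\big[W_x\Phi_Q(1-\varphi_Q)\big].$$
Along the branch to $x$, the terms $\Phi_Q(1-\varphi_Q)$ telescope to $1-\Phi_x$. The diagonal term is $\mathbf EW_x^2=\mathbf E[W_x\Phi_x]$. Now use (2.3). $\Box$

**Lemma 2.5.** *Let $t\le K'n^2$. There is $\Lambda=\Lambda(K')$ such that the event*
$$\mathcal G=\{\sqrt{\ell_k}\ge\sqrt t-\Lambda(n-k)\text{ for all }k\}$$
*satisfies $\mathbf E[W_x\mathbf 1_{\mathcal G}]\ge\frac12\mathbf EW_x$ for every $x$.*

**Proof.** Work under the probability measure proportional to $W_x\,d\mathbf P$, and put $X_k=\sqrt{\ell_k}$. Take $\lambda\ge4\sqrt{K'}$ large and $\lambda_r=\lambda(1+r^{-1/4})$. Call $r\ge1$ *bad* if $X_{n-r}<\sqrt t-r\lambda_r$. This forces $r\lambda<\sqrt t$, hence $r<n/4$. If any $r$ is bad, then some $r$ is bad while $2r$ is not.

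Fix $r$ and condition on $X_{n-2r}$ and $X_n$, with $2r$ not bad. By Fact 2(c), the probability that $r$ is bad can only increase if we lower these two values to $(\sqrt t-2r\lambda_{2r})_+$ and $\sqrt t$. A zero value is understood as a limit. The chord between the lowered values has slope in $[\lambda/2,\lambda_{2r}]$.

Consider first the unweighted bridge. By Lemma 2.2(ii), with probability at least $1/2$ we have $X_{n-j}\le\sqrt t-2j$ for all $1\le j<2r$. On that event (2.4) shows that the product of the factors $\varphi$ is at least $1/2$. So the weighting multiplies probabilities by at most $4$.

If $r$ is bad, the bridge lies below its chord at time $n-r$ by at least $(\lambda_r-\lambda_{2r})r\ge c\lambda r^{3/4}$. This has probability at most $Ce^{-c\lambda^2\sqrt r}$. The sum over $r$ is less than $1/2$ for large $\lambda$. Take $\Lambda=2\lambda$. $\Box$

### 2.3 Brownian local times on circles

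Let $B_s$ be a complex Brownian motion started at $-3/4$, and let $\tau$ be its exit time from the unit disc. Fix an integer $K_1\ge20$. For $x\in V$ put
$$z_x=2^{-n-K_1}x,\qquad H_x(z)=\log_2\left|\frac{1-\bar z_xz}{z-z_x}\right|.$$
Then $H_x(B)$ is a time-changed linear Brownian motion, which starts in $[1/4,1/2]$ and hits zero at time $\tau$. Let $L^x_k(\cdot)$ be its local time at $k$, normalized so that $\min(H_x(B),k)+L^x_k$ is a martingale up to $\tau$.

Write $L^x=(L^x_k(\tau))_{k\le n}$. Level $1$ is reached with probability $H_x(B_0)$. Conditionally on this, $L^x$ has the law of $\ell$, by the Ray–Knight theorem. Otherwise $L^x=0$.

Call $A\subset V$ *sparse* if it lies in one cell of level $4$ and its points are at least $2^{K_1+8}$ apart. Let $\kappa_0(x,y)$ be the last level at which the cells of $x$ and $y$ are equal or adjacent, diagonals included. Put
$$\kappa(x,y)=\min(n,\kappa_0(x,y)+K_1+5).$$
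Lemma 2.4 applies with $b=9\cdot4^{K_1+5}$, so
$$\mathcal I(\kappa)\le Cp(A,t).\tag{2.6}$$

Fix $x\ne y$ in a sparse set and let $k=\kappa(x,y)$. Then $k\le n-1$ and $16\le2^k|z_x-z_y|\le128$. Fix also $1\le l\le k-15$, and put $i=k-l$ and $j=l+3$. Introduce the Möbius coordinates
$$\zeta_1=2^k\frac{z-z_x}{1-\bar z_xz},\qquad\zeta_2=2^k\frac{z-z_y}{1-\bar z_yz},\qquad\zeta_0=\frac{2^i}{\zeta_1},$$
and the discs $D_\nu=\{|\zeta_\nu|\le1\}$ and $D'_\nu=\{|\zeta_\nu|\le2\}$ on the Riemann sphere. "Uniform" on their boundaries refers to $\arg\zeta_\nu$.

In the coordinate $\zeta_1$, the picture is as follows:

- $D_1$ is the unit disc.
- $D_2$ has radius close to one, and its centre is at distance between $15$ and $130$.
- $D_0$ is the exterior of the circle of radius $2^i$.
- The circles $\{H_x=j\}$ and $\{H_y=j\}$ have radius about $2^{i-3}$ and avoid all the $D'_\nu$.

In the unit disc of the $z$-plane we have
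$$|\min(H_x,j)-\min(H_y,j)|\le C2^{-i}.\tag{2.7}$$

A *passage* is a Brownian path started on some $\partial D'_\nu$ and stopped on hitting $D_0\cup D_1\cup D_2$. Let $n_\nu$ be the indicator that it ends in $D_\nu$. Let $\lambda^x,\lambda^y$ be its contributions to $L^x_j,L^y_j$. We consider the four quantities
$$n_1-n_0,\qquad n_2-n_0,\qquad\lambda^x+\lambda^y-2n_0,\qquad2^{i/2}(\lambda^x-\lambda^y).\tag{2.8}$$

Let $M,a,b\ge1$. Take three arbitrary lists of complex numbers of modulus one, numbered $0,1,2$, of lengths $M-1,a,b$. Put each list in uniformly random order, independently.

Start a passage at a given point of $\partial D'_0$. When a passage ends in $D_\nu$ at $\zeta_\nu=\zeta$, start the next one at $\zeta_\nu=2\omega\zeta$. Here $\omega$ is the next unused entry of list $\nu$, or $1$ if that list is exhausted. Stop after the $M$-th passage that ends in $D_0$.

Let $T$ be the number of passages, and let $S_1,\dots,S_4$ be the sums of the quantities (2.8) over them. Put $\Delta=T^{-1/2}\sum_r|S_r|$. Let $\Omega$ be the event that exactly $a$ passages end in $D_1$ and exactly $b$ end in $D_2$.

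**Lemma 2.6.** *Let $v=(|a-M|+|b-M|)/\sqrt{M+a+b}$. For all $u\ge0$, with absolute constants,*
$$\mathbf P(\Omega,\ \Delta\ge u)\le\frac{Ci}M\exp\big(-c(v^2+u)/i^4\big).$$

**Proof.** *Step 1: a single passage.* A passage started uniformly on $\bigcup\partial D'_\nu$ ends with the uniform law $\sigma$ on $\bigcup\partial D_\nu$. Indeed, take a function harmonic outside the $D_\nu$. The difference of its means over $\partial D'_\nu$ and $\partial D_\nu$ is a fixed multiple of its flux, and the three fluxes sum to zero.

From this uniform start, $\mathbf En_\nu=1/3$. Both $H_x$ and $H_y$ have mean $l+1$ on $\partial D'_0$ and mean $l$ on $\partial D_0$, and both exceed $j$ on $D'_1\cup D'_2$. Optional stopping gives $\mathbf E\lambda^x=\mathbf E\lambda^y=1/3$. So each quantity $d$ in (2.8) has mean zero from the uniform start.

From any start, $\mathbf Ee^{c|d|}\le C$. For $\lambda^x$ and $\lambda^y$ this follows from Khasminskii's lemma, since their means are at most $4$ from every point outside the $D_\nu$. For the last quantity, put $h=\min(H_x,j)-\min(H_y,j)$ and apply Itô's formula to $h(B)^2$. By (2.7), the martingale $h(B)+L^x_j-L^y_j$ has expected quadratic variation at most $C2^{-i}$ from every such point. Khasminskii's lemma applies to this quadratic variation, and the exponential martingale gives the claim.

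Harnack's inequality gives two minorizations.

- From any start, the law of the endpoint is at least $c/i$ times the uniform law on $\partial D_1$.
- From $\partial D'_1\cup\partial D'_2$, the law of the endpoint restricted to $\{\lambda^x=\lambda^y=0\}$ is at least $p_0$ times the uniform law on $\partial D_1\cup\partial D_2$. Here $p_0\in(0,1/2)$ is absolute.

We generate each passage from $\partial D'_1\cup\partial D'_2$ by first tossing a $p_0$-coin. On success the passage is a *reset*: its endpoint has the latter uniform law and $\lambda^x=\lambda^y=0$. On failure we use the residual law.

*Step 2: a modification.* Change the rules so that a reset uses up no list entry. This does not change $\mathbf P(\Omega,\Delta\ge u)$. To see this, fix the sequence of discs visited and of coin outcomes, consistent with $\Omega$. Only the entries that precede passages other than resets have any effect. Under either rule they occupy distinct positions in the lists, so they have the same joint law. We use the modified rules from now on.

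*Step 3: an exponential bound.* Let $d$ be one of the quantities (2.8) and $S$ its sum. Let $s_r$ be the endpoint of the $r$-th passage. The entries still unused at that moment, chosen uniformly, define a transition kernel $\mathcal P_r$ on $\bigcup\partial D_\nu$. They also define the mean $\bar d_r(s)$ of the next value of $d$. By Step 1, $\sigma\mathcal P_r=\sigma$ and $\int\bar d_r\,d\sigma=0$, whatever these entries are.

The first minorization shows that $\gamma_r=\sum_{q\ge0}\mathcal P_r^q\bar d_r$ satisfies $\|\gamma_r\|_\infty\le Ci$. The variables
$$d_{r+1}+\gamma_r(s_{r+1})-\gamma_r(s_r)$$
are martingale differences. Their conditional moment generating functions are at most $e^{Ci^2\theta^2}$ for $|\theta|\le c/i$.

Removing one of $q$ remaining entries changes $\mathcal P_r$ and $\bar d_r$ by at most $C/q$. We have
$$(I-\mathcal P_r)(\gamma_r-\gamma_{r+1})=\bar d_r-\bar d_{r+1}+(\mathcal P_r-\mathcal P_{r+1})\gamma_{r+1},$$
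so the removal changes $\gamma_r$ by at most $Ci^2/q$. Over $T$ passages these changes sum to at most $Ci^2(1+\log T)$.

Thus $S-d_1$ differs from the sum of the martingale differences by at most $Ci^2\sqrt T$. Use $|\theta|i^2\sqrt T\le1+i^4\theta^2T$ and optional stopping. We obtain a constant $C_1$ with
$$\mathbf E\exp(\theta S-C_1i^4\theta^2T)\le C,\qquad|\theta|\le c/i.\tag{2.9}$$

*Step 4: a local bound.* Let $J_0$ be the number of maximal runs of consecutive resets. Delete from each run all resets but the last, and condition on the remaining record. The numbers $(I_1,I_2)$ of deleted resets ending in $D_1$ and $D_2$ then form a sum of $J_0$ independent vectors. Each vector is a geometric count split by fair coins.

Let $|\theta|\le c/i^4$ and $Y=\theta S-2C_1i^4\theta^2T$. Given the record, $Y$ is an affine function of $(I_1,I_2)$ with small coefficients, and $\Omega$ prescribes the value of $(I_1,I_2)$. After tilting by $e^Y$ the summands remain independent, and each gives mass at least $c$ to each of $(0,0),(1,0),(0,1)$. So the largest atom of their sum is at most $C/(J_0+1)$.

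Each of the $M$ journeys from $\partial D'_0$ to $D_0$ contains a reset with conditional probability at least $c/i$. Hence $\mathbf E(J_0+1)^{-2}\le Ci^2/M^2$. By the Cauchy–Schwarz inequality and (2.9) at $2\theta$,
$$\mathbf E[e^Y;\Omega]\le C\,\mathbf E\frac{e^Y}{J_0+1}\le\frac{Ci}M.$$

On $\Omega\cap\{\Delta\ge u\}$ we have $T=M+a+b$ and $|S_r|\ge u\sqrt T/4$ for some $r$. Taking $\theta=\pm ci^{-4}\min(u/\sqrt T,1)$ bounds the probability of this event by
$$\frac{Ci}M\exp\big(-ci^{-4}\min(u^2,u\sqrt T)\big).$$
Finally, $\Delta\ge v$ on $\Omega$ and $v\le2\sqrt T$. Replace $u$ by $\max(u,v)$. $\Box$

**Lemma 2.7.** *If $A$ is sparse and $0<t\le K'n^2$, then $\mathbf P(\max_{x\in A}L^x_n\ge t)\ge c\,p(A,t)$, where $c=c(K',K_1)$.*

**Proof.** Let $Z=\sum_x(W_x\mathbf 1_{\mathcal G})(L^x)$. By (2.3) and Lemma 2.5, $\mathbf EZ\ge p(A,t)/8$. In view of (2.6) and the second moment inequality, it suffices to prove $\mathbf EZ^2\le C\mathcal I(\kappa)$.

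The diagonal terms of $\mathbf EZ^2$ are bounded by those of $\mathcal I(\kappa)$. For $k<n$, the set $\{\kappa=k\}$ is a union of products $Q\times Q'$ of cells of level $k$. Fix one of them, and put
$$\Phi_l(\ell)=\prod_{r\le l}\varphi_{Q_r(x)}(\ell_r)\,\varphi_{Q_r(y)}(\ell_r),\qquad l<k.$$
This does not depend on the choice of $x\in Q$ and $y\in Q'$. The contribution of $Q\times Q'$ to $\mathcal I(\kappa)$ is
$$\mathcal I_{Q,Q'}=\mathbf E\big[\Phi_{k-1}(\ell)f_Q(\ell_k)f_{Q'}(\ell_k)\big].$$
We show that its contribution to $\mathbf EZ^2$ is at most $C\mathcal I_{Q,Q'}$.

*Step 1: replacing the outer circles of $y$ by those of $x$.* Fix $x,y$ and $l\le k-15$, with $i$ and $j$ as before. After first reaching $\partial D'_0$, the Brownian path alternates between passages and *excursions* from some $\partial D_\nu$ to $\partial D'_\nu$. Let $M,a,b$ count the passages before $\tau$ that end in $D_0,D_1,D_2$. All three are positive when $L_n^x,L_n^y>0$, which we may assume. Let $\Delta_l$ be the value of $\Delta$ for these passages. We claim that
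$$\delta_j:=\Big|\sqrt{L^x_j}-\sqrt{L^y_j}\Big|\le2\cdot2^{-i/4}\Delta_l.\tag{2.10}$$

By the definition of $\Delta_l$,
$$|L^x_j-L^y_j|\le2^{-i/2}\Delta_l\sqrt T,\qquad L^x_j+L^y_j\ge2T/3-\Delta_l\sqrt T.$$
If $\sqrt T\ge3\Delta_l$, use $\delta_j\le|L^x_j-L^y_j|/(L^x_j+L^y_j)^{1/2}$. Otherwise use $\delta_j^2\le|L^x_j-L^y_j|$. This proves (2.10).

Now let $j$ be the smallest level in $[4,k-12]$ with $\delta_j>(k-j)^{-2}$, or $j=k-12$ if there is none. Put $l=j-3$. The factors $\varphi$ of levels $1,2,3$ equal one, because $A$ is sparse. So by (2.4), replacing $L^y$ by $L^x$ in the factors of $W_y$ up to level $l$ costs a bounded factor. We bound the factors of levels strictly between $l$ and $k$ by one.

Put $u_{15}=0$ and $u_i=2^{i/4}/(2i^2)$ for $i>15$, and let
$$\Psi_l=\Phi_l\,\mathbf 1\{\sqrt{\ell_l}\ge\sqrt t-\Lambda(n-l)\}.$$
By (2.10) we obtain
$$(W_x\mathbf 1_{\mathcal G})(L^x)\,W_y(L^y)\le C\sum_{l=1}^{k-15}\Psi_l(L^x)\,\psi_{x,k}(L^x)\,\psi_{y,k}(L^y)\,\mathbf 1\{\Delta_l\ge u_{k-l}\}.\tag{2.11}$$

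*Step 2: exchangeability.* Fix $l$. View each excursion in its coordinate $\zeta_\nu$, rotated to start at $1$ and up to time change. By the strong Markov property and conformal invariance, we may build the Brownian path from its initial piece, three independent i.i.d. sequences of such excursions, and independent randomness for the passages.

In this construction $M$ is the index of the first excursion of sequence $0$ that hits the unit circle. Given $M$, the factor $\Psi_l(L^x)$ depends only on the initial piece and on sequence $0$. It is symmetric in the first $M-1$ excursions.

Next sum over the possible values of $a$ and $b$. The factor $\psi_{x,k}(L^x)$ becomes a symmetric function of the first $a$ excursions of sequence $1$. The factor $\psi_{y,k}(L^y)$ becomes a symmetric function of the first $b$ excursions of sequence $2$. So we may permute the three groups at random without changing the expectation.

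The passages depend on the excursions only through their endpoints. Hence, conditionally on the unpermuted excursions and the initial piece, Lemma 2.6 bounds the probability that the counts are $a,b$ and that $\Delta_l\ge u_i$. The bound does not depend on the excursions, and the remaining expectation factorizes.

The local time at level $k$ of $a$ excursions is a gamma variable $\Gamma_a$ of shape $a$, and the deeper levels follow the kernel $P_1$. Given $L_1^x,\dots,L_l^x$, the number $M$ is Poisson with mean $L_l^x$. Let $E_l$ be the expectation of the $l$-th term of (2.11), summed over $x\in Q$ and $y\in Q'$. By (2.3),
$$E_l\le\mathbf E\Big[\Psi_l(\ell)\mathbf 1_{\{M\ge1\}}\sum_{a,b\ge1}\frac{Ci}Me^{-c(v^2+u_i)/i^4}\,\mathbf Ef_Q(\Gamma_a)\,\mathbf Ef_{Q'}(\Gamma_b)\Big],\tag{2.12}$$
where $M$ is Poisson$(\ell_l)$ given $\ell_1,\dots,\ell_l$.

*Step 3: summation.* Put $h=\max(\ell_l,1)$. Where $\Psi_l>0$, the coefficient in (2.5) is at most $6+2\Lambda(n-l)/(n-k)\le Ci$. We also have $\mathbf P(\sqrt{\Gamma_a}\ge\sqrt a+z)\le e^{-z^2}$ and $|\sqrt a-\sqrt M|\le3v$. Hence
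$$\mathbf Ef_Q(\Gamma_a)\le f_Q(h)\exp\big(Ci^2+Civ+Ci(\sqrt M-\sqrt h)_+\big),$$
and similarly for $Q'$ and $b$.

At most $CM(1+z)^4$ pairs $(a,b)$ have $v\le z$. The Poisson tail gives
$$\mathbf E\big[e^{Ci(\sqrt M-\sqrt h)_+};M\ge1\mid\ell_l\big]\le e^{C'i^2}\min(\ell_l,1).$$
So (2.12) yields
$$E_l\le\exp(Ci^6-cu_i/i^4)\;\mathbf E\big[\Phi_l(\ell)\min(\ell_l,1)f_Q(h)f_{Q'}(h)\big].$$

For every $s$ we have $P_1(s,[\max(s,1),\infty))\ge c\min(s,1)$. Iterating gives $\mathbf P(\ell_k\ge h\mid\ell_l)\ge c^i\min(\ell_l,1)$. Since $\varphi\ge1/4$ and the functions $f$ increase, the last expectation is at most $C^i\mathcal I_{Q,Q'}$.

Finally, $\sum_iC^i\exp(Ci^6-cu_i/i^4)<\infty$, because $u_i$ grows exponentially. So $\sum_lE_l\le C\mathcal I_{Q,Q'}$. $\Box$

## 3. Proofs of the results in dimension two

**Proof of Theorem 1.2.** Choose $K_1$ large in terms of $g$ and $K$, and then choose $n_0$ large. Both $\mathbf P(\xi_A\ge m)$ and $p(A,t)$ are monotone and subadditive in $A$. So in each half of the proof we may split $A$ into a bounded number of parts and treat one part. By (1.1) and (1.4), $\mathbf P(\xi_A\ge m)\asymp\mathrm{Cap}_m(A)$.

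*Lower bound.* We may assume that $A$ is sparse. Put $\alpha_x=(G(x,x)-1)/n$, so that $|\alpha_x-g|\le(K+1)/n$. In Lemma 2.1 take
$$U^x=\alpha_x\min(H_x(B),n),\qquad R^x=\alpha_xL^x_n(\cdot),$$
both stopped at $\tau$.

When $R^x$ increases, $H_x(B)=n$, so $U^x=G(x,x)-1$. At such a time, for $y\ne x$,
$$\min(H_y(B),n)\ge n+K_1-2-\log_2|x-y|.$$
Hence $U^y\ge G(x,y)$, provided that $g(K_1-2)\ge2K+1$.

A Poisson variable of mean at least $m$ is at least $m$ with probability at least $1/2$. Lemmas 2.1 and 2.7 therefore give
$$C\,\mathrm{Cap}_m(A)\ge\mathbf P\big(\max_x\alpha_xL^x_n\ge m\big)\ge c\,p(A,m/g+Cn).$$
Here we used $m\le Kn^2$. By (2.2), the right side is at least $c\,p(A,m/g)$.

*Upper bound.* We may assume that $A$ lies in one cell of level $K_1+1$. Form a new tree by taking this cell as the root and appending a path of $K_1$ edges to every leaf. It has $n$ levels, and distinct $x,y$ now separate at level $x\wedge y-K_1$. Let $p'(t)$ be the probability (1.2) for the new tree.

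Take the weights $W_x$ of the new tree and evaluate them along the branches of the *original* tree. Their sum has mean $p'(t)$. Its second moment is $\mathcal I(\kappa)$, where $\kappa$ is the original $x\wedge y$. Lemma 2.4 for the new tree applies with $b=4^{K_1}$. The second moment inequality gives
$$p'(t)\le4^{K_1+1}p(A,t).\tag{3.1}$$

Now put $\alpha_x=G(x,x)/n$. Replace the path appended at $x$ by a single edge of resistance $K_1-1/\alpha_x>0$, crossed at the reciprocal rate. Run the walk on this network from the root, with the same killing as before. Let $R^x$ be $\alpha_x$ times the time spent so far at $x$. Let $U^x$ be $\alpha_x$ times the expected remaining time at $x$.

Then $U^x_0=\alpha_x$. While the walk is at $x$, we have $U^x=\alpha_x(n-1/\alpha_x)=G(x,x)-1$. At the same times, for $y\ne x$,
$$U^y=\alpha_y(x\wedge y-K_1)\le g\,(x\wedge y-1)-K\le G(x,y),$$
provided that $g(K_1-1)\ge2K$. So Lemma 2.1 gives $\mathrm{Cap}_m(A)\le C\,\mathbf P(\max_x\Pi_x\ge m)$.

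Replace each $\Pi_x$ by a sum of $\Pi_x$ independent exponentials of mean $1/\alpha_x$. This applies the kernel $P_{1/\alpha_x}$, independently at each leaf, to the time spent there. By the semigroup property, the results have the joint law of the leaf times in the new tree. Since $\mathbf P(\Gamma_m\ge m)\ge1/3$,
$$\mathbf P(\max_x\Pi_x\ge m)\le3p'\big(\min_xm/\alpha_x\big)\le Cp'(m/g).$$
The last step uses (2.2). Now apply (3.1). $\Box$

**Proof of Corollary 1.1.** Relabel the states of $A'$ by the corresponding points of $A$. Condition (1.4) still holds with a larger constant. So both probabilities are comparable to $p(A,m/g)$. $\Box$

**Proof of Corollary 1.2.** Let $\mu(s)$ be the sum of the two main terms in the statement. If $\delta=2$, let $A_N=V$. If $\delta=1$, let $A_N$ consist of $N$ consecutive points of $L$, relabelled $(0,0),\dots,(N-1,0)$. The tree of $A_N$ is $2^\delta$-ary.

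Start the walk uniformly on $A_N$ and kill it with probability $N^{-2}$ per step. Apply Fact 1, Theorem 1.2 and Theorem C, the last integrated over $h$. They give
$$\lim_{u\to\infty}\limsup_{N}\mathbf P\big(\xi_{A_N}\ge\mu(N^2)+u\log N\big)=0,\qquad\liminf_N\mathbf P\big(\xi_{A_N}\ge\mu(N^2)\big)>0.\tag{3.2}$$

The law of $\xi_A(s)$ is the same for every starting point in $A$. Choose $N$ between $R\sqrt s$ and $2R\sqrt s$. With probability tending to one as $R\to\infty$, the walk is alive at time $s$ and has visited no point of $A\setminus A_N$. So the first part of (3.2) gives tightness of the upper tail.

The lifetime exceeds $RN^2$ with probability at most $e^{-R}$. So the second part of (3.2) shows that, for large $s'$ and any starting point in $A$,
$$\mathbf P\big(\xi_A(s')\ge\mu(s')-C\log s'\big)\ge c.$$
As in [2], we run successive trials of $s'$ steps, each starting at the next visit to $A$.

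When $A=L$, the visits to $A$ are the zeros of a centred one-dimensional walk of finite variance. Its return time exceeds $u$ with probability at most $C/\sqrt u$. So the probability of fewer than $\eta\sqrt s$ visits by time $s$ is at most $C\eta$. On the other hand, $k$ trials contain on average at most $Ck\sqrt{s'}$ visits. Markov's inequality with $\eta=(k^2s'/s)^{1/4}$ gives
$$\mathbf P\big(\xi_A(s)<\mu(s')-C\log s'\big)\le(1-c)^k+C(k^2s'/s)^{1/4}.\tag{3.3}$$
For $A=\mathbb Z^2$ this bound is immediate. Taking $s'=\lfloor s/k^3\rfloor$ with $k$ large gives tightness of the lower tail. $\Box$

**Proof of Corollary 1.3.** Theorem B supplies the upper bound for lines and the lower bound for discs. For the lower bound on lines, use (3.3) with $s'=\lfloor s^{1-\varepsilon}\rfloor$ and $k=\lfloor s^{\varepsilon/4}\rfloor$. The right side is summable along powers of two. The Borel–Cantelli lemma and monotonicity finish this case.

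For discs, note that the walk stays in $B(4N)$ up to time $N$. By symmetry it suffices to treat $A=[0,2^j)^2\cap\mathbb Z^2$, where $2^{j-1}\le r(N)<2^j$. Let $m=\lceil g(\sqrt{\log4}+2\varepsilon)^2j^2\rceil$.

The time spent at the cell $A$ of the tree exceeds $\varepsilon^2j^2$ with probability at most $e^{-\varepsilon^2j^2/n}$. By (1.5) and Fact 2(a),
$$\mathbf P_0(\xi_A\ge m)\le Cn\Big(e^{-\varepsilon^2j^2/n}+4^je^{-(\sqrt{\log4}+\varepsilon)^2j}\Big).$$
This is summable in $n$, since $j\ge cn^\beta$ for some $\beta>1/2$. As $gj^2\log4\sim(4/\pi)(\log r)^2$, the Borel–Cantelli lemma and monotonicity apply again. $\Box$

## 4. Proof of the result in higher dimension

**Proof of Theorem 1.3.** Let $\mathcal E(\mu)$ be the expression to be minimized. By (1.1), $\sum_yG(x,y)w_y\le1$ for every $x$. Also $w_y\le\rho^{m-1}$. So the measure $\mu=w/\mathrm{Cap}_m(A)$ has $\mathcal E(\mu)\le(1+1/\rho)/\mathrm{Cap}_m(A)$. This is one of the two bounds.

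For the other, we estimate $\pi(x,y)=\mathbf P_x(\xi(x)\ge m,\ \xi(y)\ge m)$ for $x\ne y$. As in [3], watch the walk only on $\{x,y\}$. At each transition it stays with some probability $q\le\rho$, switches with some probability $\sigma$, and otherwise escapes. Let $h=G(x,y)/G(0,0)$. Then $\sigma\le h\le\rho$, and
$$q+\sigma=1-\frac1{G(0,0)+G(x,y)}=\frac{\rho+h}{1+h}\le\frac{2\rho}{1+\rho}<\sqrt\rho.$$
Hence we always have
$$\pi(x,y)\le(q+\sigma)^{2m-1}\le C\rho^{(1+c)m}.$$
If $m^2h\le1$, we separate the paths with one switch from those with at least two. This gives
$$\pi(x,y)\le\frac{\sigma q^{2m-2}}{(1-q)^2}+\sum_{r\ge2m-1}r^2\sigma^2(q+\sigma)^{r-2}\le Ch\rho^{2m}.$$

For each $x$, at most $Cm^{2d}$ points $y$ have $m^2h>1$. For those pairs use $2\mu(x)\mu(y)\le\mu(x)^2+\mu(y)^2$. With $\pi(x,x)=\rho^{m-1}$, we obtain
$$\rho^{-2m}\sum_{x,y}\pi(x,y)\mu(x)\mu(y)\le C\mathcal E(\mu).$$

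Let $Z=\rho^{-m}\sum_x\mu(x)\mathbf 1\{\xi(x)\ge m\}$, and start the walk at a distant point $z$. Then $\mathbf E_zZ\ge cG(z,0)$. By the strong Markov property on first hitting $\{x,y\}$, we also have $\mathbf E_zZ^2\le CG(z,0)\mathcal E(\mu)$. Thus
$$\mathbf P_z(\xi_A\ge m)\ge cG(z,0)/\mathcal E(\mu).$$
By (1.1), the left side divided by $G(z,0)$ tends to $\mathrm{Cap}_m(A)$ as $z\to\infty$. $\Box$

## 5. Further consequences and open problems

### 5.1 The Cauchy walk

Section 5.1 of [2] considers a one-dimensional walk whose steps, after division by two, have characteristic function $1-|\sin(\theta/2)|$. Its maximal local time $\eta(s)$ is shown there to lie asymptotically between $(\log s)^2/(2\pi)$ and $2(\log s)^2/\pi$.

Kill this walk with probability $1/N$ per step. The calculation in Fact 1 gives
$$G(0,x)=\frac2\pi\log\frac N{1+|x|}+O(1),\qquad|x|\le N.$$
So Theorem 1.2 applies to every subset of an interval of length $N$, with a uniform start in that interval. The displacement up to time $s$ is $O_{\mathbf P}(s)$. The proof of Corollary 1.2, with $N$ of order $s$ and no waiting between trials, gives
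$$\eta(s)=\frac2\pi(\log s)^2-\frac4\pi\log s\,\log\log s+O_{\mathbf P}(\log s).$$

### 5.2 Open problems

1. For the walk started at the origin, (1.5) is sharp on any set where $G(0,\cdot)$ varies by a bounded factor. Every $A\subset V$ splits into $O(\log\log N)$ such sets, so at most this factor is lost. Can the loss be removed by starting the tree walk at the leaf $0$?

2. Does Theorem 1.2 remain true when the level $m$ depends on the site? This would compare the joint tails of the two local time fields.

3. The moment assumption in Corollary 1.2 is used only to obtain the bounded error in (1.4). What is the correct centering when the steps have finite variance but this error is unbounded?

## References

[1] Biskup, M. and Louidor, O.: A limit law for the most favorite point of simple random walk on a regular tree. arXiv:2111.09513.

[2] Csáki, E., Földes, A. and Révész, P.: Maximal local time of a $d$-dimensional simple random walk on subsets. arXiv:math/0401233.

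[3] Csáki, E., Földes, A. and Révész, P.: Heavy points of a $d$-dimensional simple random walk. arXiv:math/0504242.

[4] Dembo, A., Peres, Y., Rosen, J. and Zeitouni, O.: Thick points for planar Brownian motion and the Erdős–Taylor conjecture on random walk. *Acta Math.* **186** (2001), 239–270.

[5] Eisenbaum, N.: Inequalities for permanental processes. *Electron. J. Probab.* **18** (2013), 1–15.

[6] Jego, A.: Thick points of random walk and the Gaussian free field. arXiv:1809.04369.

[7] Jego, A.: Critical Brownian multiplicative chaos. arXiv:2005.14610.

[8] Karlin, S. and Rinott, Y.: Classes of orderings of measures and related correlation inequalities I. *J. Multivariate Anal.* **10** (1980), 467–498.

[9] Lawler, G. F. and Limic, V.: *Random Walk: A Modern Introduction.* Cambridge University Press, 2010.

[10] Lyons, R.: Random walks, capacity and percolation on trees. *Ann. Probab.* **20** (1992), 2043–2088.

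[11] Pemantle, R. and Peres, Y.: Galton–Watson trees with the same mean have the same polar sets. *Ann. Probab.* **23** (1995), 1102–1124.

[12] Peres, Y.: Intersection-equivalence of Brownian paths and certain branching processes. *Comm. Math. Phys.* **177** (1996), 417–434.

[13] Rosen, J.: Tightness for thick points in two dimensions. arXiv:2203.14394.
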